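\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}

\title{Statistical query lower bounds for Gaussian polytopes and monotone DNF via linearization and local correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider two noiseless learning problems: intersections of $k$ halfspaces under the standard Gaussian measure, and monotone DNF formulas with $k$ terms under the uniform measure. At constant accuracy both can be solved in quasi-polynomial time, and whether polynomial time suffices is a long-standing question. We answer it negatively for statistical query algorithms. In both problems, any constant advantage over random guessing requires $k^{\Omega(\log k/(\log\log k)^3)}$ queries or inverse tolerance, already in dimension $k^{o(1)}$. The exponent is optimal up to the factor $(\log\log k)^3$. The hard instances come from a nonlinear moment problem, which we solve in two steps. We first neglect overlaps, as in the Born approximation, and solve a linear problem over positive measures. We then correct its solution locally, using the exact forward map.
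\end{abstract}

\section{Introduction}
Many classification rules accept a point when it satisfies every constraint in a list. Linear constraints give polytopes, and Boolean clauses give the negations of DNF formulas. Learning such rules from random examples is one of the oldest problems in computational learning theory.

Since the general problem appears intractable, much effort has gone into two favorable cases: polytopes under the Gaussian measure, and monotone formulas under the uniform measure. In these cases the relevant directions or variables show up in moments of order at most two. The usual lower bounds, which hide a subspace or a parity, therefore do not apply. Nevertheless, the best algorithms are only quasi-polynomial in the number of constraints.

We show that this cost is necessary in the statistical query model. To do so, we treat constraints as weak scatterers, in a construction that resembles the ``linearize and locally optimize'' approach that Alberti, Petit and Santacesaria \cite{APS} introduced for inverse scattering.

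\subsection{Problem formulation}
We work in two settings, each with a probability space and a family of \emph{atoms}.
\begin{itemize}
\item[(G)] The space is $\RR^n$ with the standard Gaussian measure. Atoms are halfspaces $\{x: v\cdot x>t\}$.
\item[(B)] The space is $\{-1,1\}^n$ with the uniform measure. Atoms are monotone terms $\{x: x_i=1\text{ for all }i\in A\}$.
\end{itemize}
The target $f$ is the indicator of the complement of a union of at most $k$ atoms. In (G) it is an intersection of $k$ halfspaces. In (B), $1-f$ is a monotone DNF with $k$ terms, and learning $f$ is the same as learning $1-f$.

A \emph{statistical query} (SQ) algorithm \cite{Kearns} adaptively submits measurable functions $\phi(x,y)\in[-1,1]$. For each of them, an oracle returns a number within a tolerance $\tau$ of $\E\,\phi(x,f(x))$. The algorithm outputs a $\{0,1\}$-valued hypothesis $\hat f$, whose error is $\PP(\hat f(x)\ne f(x))$. We say that it has \emph{budget} $W$ if it makes at most $W$ queries and $\tau\ge1/W$. It may be randomized, and neither its running time nor the form of $\hat f$ is restricted. We ask whether a budget polynomial in $n$ and $k$ suffices to reach a small constant error.

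\subsection{Related works}
\paragraph{Intersections of halfspaces.} After the work of Blum and Kannan \cite{BK} for fixed $k$, Klivans, O'Donnell and Servedio \cite{KOS} solved (G) at constant accuracy in time $n^{O(\log k)}$. Vempala \cite{Vempala} made the dependence on $n$ polynomial, while the dependence on $k$ stayed quasi-polynomial. We refer to \cite{PV} for a recent account. The known super-polynomial lower bounds concern harder problems. Those of \cite{KS,Tiegel} use specially designed input distributions. The closest one, due to Hsu, Sanford, Servedio and Vlatakis-Gkaragkounis \cite{HSSV}, gives $n^{\tilde\Omega(\log k)}$ for Gaussian inputs but requires adversarial label noise. A bound $n^{\Omega(\log(k/\epsilon))}$ is proved in \cite{DIKM} in a different model, based on positive and unlabeled examples. We know of no super-polynomial lower bound for (G) itself. By contrast, positive combinations of ReLUs with Gaussian inputs have recently been shown to be learnable in polynomial time \cite{DDWZ,Zheng}.

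\paragraph{Monotone formulas.} At constant accuracy, Verbeurgt's algorithm \cite{Verbeurgt} solves (B) in time $n^{O(\log k)}$, and Servedio's \cite{Servedio} in time $\mathrm{poly}(n)\,k^{O(\log k)}$. Polynomial algorithms exist for monotone decision trees \cite{OS} and for random monotone DNF \cite{JLSW}. Feldman, Lee and Servedio \cite{FLS} proved super-polynomial SQ lower bounds for monotone formulas of depth three, and of depth four for error close to $1/2$. Lower bounds for monotone functions with label noise are given in \cite{DFTWW}. To our knowledge, the noiseless case of depth two has remained open.

\paragraph{Related tools.} In \cite{APS}, the Foldy--Lax forward map is split into its linear Born approximation and an error, which is small for weak and separated scatterers. This error is treated as noise in a linear problem over measures, whose solution initializes a local nonlinear step. Our construction has a similar two-step structure, although none of the theorems of \cite{APS} is used. Replacing many weak scatterers by a smooth effective medium goes back to Foldy \cite{Foldy}. Hiding a structure by matching moments is the method of \cite{DKS}. Our random sets combine Nazarov's polytopes \cite{Nazarov} and Talagrand's formulas \cite{Talagrand} with two-level Poisson cascades of the type introduced by Ruelle \cite{Ruelle}.

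\subsection{Contributions}
In both settings, we prove that an SQ algorithm with budget
\[
k^{c\log k/(\log\log k)^3}
\]
has error $1/2-o(1)$ on some target (Theorems \ref{thm:G} and \ref{thm:B}). Here $c>0$ is an absolute constant. The labels are noiseless, and the input distribution is exactly Gaussian or uniform. The algorithms of \cite{KOS,Verbeurgt} thus have the best exponent achievable with statistical queries, up to a power of $\log\log k$. The bounds are unconditional, but they do not cover algorithms outside the SQ model.

The main ingredient is a polytope, or a negated monotone DNF, whose low-degree moments are almost exactly those of the exponential of a polynomial of fixed degree (Proposition \ref{prop:block}).

\paragraph{Structure of the paper.} Section \ref{sec:background} gives the criterion we use for SQ lower bounds, and Section \ref{sec:overview} describes the approach. Section \ref{sec:hard} derives the theorems from Proposition \ref{prop:block}, which is proved in Section \ref{sec:block}. Two auxiliary lemmas are proved in Appendix \ref{app}.

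\subsection{Notations}\label{sec:not}
\paragraph{General notations.} The letters $c,C$ denote positive absolute constants that may change from line to line. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and inner product. The construction depends on a small intensity $w>0$, and asymptotic notation refers to $w\to0$. We set
\[
\ell=\log(1/w),\qquad m=\lceil\ell^8\rceil,\qquad T=\lfloor c_0\ell/\log\ell\rfloor,\qquad \Lambda=m^{C_0T},
\]
\[
J=\lceil\ell\rceil,\qquad D=26\log J,\qquad \alpha=\frac1{20D},\qquad b=24\ell,\qquad \beta=b/\alpha=O(\ell\log\ell).
\]
The constant $C_0$ is chosen first, large enough for $\Lambda$ to absorb the factors $m^{O(T)}$ below. We then choose $c_0\in(0,1)$ so that $\Lambda\le w^{-1/100}$.

\paragraph{Blocks.} Let $(\Omega,\mu)$ be the space of (G) or (B) in dimension $m$. We define
\[
r(x)=\frac{|x|^2}m-1\ \text{ in (G)},\qquad r(x)=\frac1m\sum_i x_i\ \text{ in (B)},\qquad s(x)=\frac\beta2\,r(x),
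\]
and the typical set $\cT=\{|r|\le\ell^{-2}\}$. By Bernstein's inequality, $\mu(\cT^c)\le2e^{-c\ell^4}$ and $\|s\|_{L^{4\ell}}\le1$. On $\cT$ we have $s=o(1)$.

Let $\cP$ be the space of polynomials of degree at most $T$ on $\Omega$, and $\Pi$ the orthogonal projection onto it. We have $\dim\cP\le(m+1)^T\le\Lambda$. On $\cT$, the Hermite or Walsh basis of $\cP$ is bounded by $(3\sqrt m)^T$. Hence, for $p\in\cP$ and bounded $F$,
\begin{equation}\label{eq:proj}
\sup_{\cT}|p|\le\tfrac12\Lambda\|p\|,\qquad \|\Pi F\|\le\tfrac12\Lambda\|F\one_{\cT}\|_1+e^{-\ell^3}\|F\|_\infty .
\end{equation}

\paragraph{The effective medium.} For a univariate polynomial $P$, define the polynomial
\begin{equation}\label{eq:A}
\cA P(s)=\int_0^\infty e^{-t}t^\alpha P(s-\log t)\,dt .
\end{equation}
Let $P_0(u)=1+2\alpha u+(2\alpha u)^2$ in (G), and $P_0(u)=1+2\alpha u$ in (B). We set
\[
Q=\cA P_0,\qquad g(x)=e^{-wQ(s(x))}.
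\]
The coefficients of $Q-1$ are $O(\alpha)$. In (G), $Q$ is quadratic and positive. In (B), it is affine and $|wQ(s(x))|\le1$. In both cases,
\begin{equation}\label{eq:g}
\|1-g-wQ(s)\|=O(w^2).
\end{equation}

\section{Background on statistical queries}\label{sec:background}
SQ lower bounds are usually derived from families of weakly correlated targets \cite{BFJKMR}. Correlations may be measured after subtracting a common function (see \cite{FLS}), and on average over pairs \cite{FGRVX}. We include a proof of the version we need.

\begin{lemma}\label{lem:sq}
Let $f,f'$ be independent copies of a random $\{0,1\}$-valued function. Let $\bar f\in L^2$ be deterministic, with $\E|\langle f-\bar f,f'-\bar f\rangle|\le\delta$. Then there is a valid oracle against which every SQ algorithm with budget $W\ge1$ has expected error at least
\[
\tfrac12-\|\bar f-\tfrac12\|_1-3W^2\sqrt\delta .
\]
\end{lemma}
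\begin{proof}
Fix $F\in L^2$ and let $\sigma$ be the sign of $\langle F,f-\bar f\rangle$. Then
\begin{equation}\label{eq:sq}
\E|\langle F,f-\bar f\rangle|=\langle F,\E[\sigma(f-\bar f)]\rangle\le\|F\|\sqrt\delta .
\end{equation}
The value of a query $\phi$ is $\E\phi(x,0)+\langle F,f\rangle$, where $F=\phi(\cdot,1)-\phi(\cdot,0)$. Define its reference value by replacing $f$ with $\bar f$. The oracle returns the reference value when this is valid, and the true value otherwise.

Fix the random bits of the algorithm and run it on reference values. The resulting queries and hypothesis $\hat f$ do not depend on $f$. By \eqref{eq:sq} and Markov's inequality, the actual run differs from this one with probability at most $2W^2\sqrt\delta$. The error of $\hat f$ is $\frac12+\langle1-2\hat f,f-\frac12\rangle$. By \eqref{eq:sq}, its mean is at least $\frac12-\|\bar f-\frac12\|_1-\sqrt\delta$.
\end{proof}

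\section{Overview of the proposed approach}\label{sec:overview}
Our target is a product of about $1/w$ copies of a function $h=1-\one_U$. Here $U\subset\Omega$ is a union of atoms of measure about $w$, and each copy acts on a hidden block of $m$ variables. Convexity or monotonicity prevents all the nonconstant low-degree coefficients of $h$ from vanishing. We ask instead that they agree with those of $g$. Since $\log g$ has degree at most four, the blocks can be arranged so that the product of the copies of $g$ does not depend on their positions.

We must therefore solve $\Pi\one_U\approx\Pi(1-g)$ to very high accuracy. This is an inverse problem whose forward map, from the atoms to the moments of their union, is nonlinear. Inclusion--exclusion plays the role of the multiple scattering series.

\paragraph{Linear step.} We group atoms into clusters and treat overlaps between clusters as an error. The problem is then linear in a positive measure on clusters. Single random atoms produce increasing exponentials in $s$, whose derivatives cannot cancel. Clusters saturate, and produce the profiles $e^{\alpha s}(1-\exp(-\lambda e^s))$. Positive mixtures of these can imitate $Q$ to order $J$ with $\alpha$ as large as $c/\log J$. The number of atoms is $w^{-O(1/\alpha)}=w^{-O(\log\ell)}$, whereas the lower bound will be $w^{-cT}$.

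\paragraph{Nonlinear step.} The linear step leaves a residual that is only polynomially small in $w$. We remove it by adding atoms of geometrically decreasing measure. Each stage evaluates the residual with the exact forward map and halves our bound on it.

\section{Hardness guarantees}\label{sec:hard}
The outcome of the two steps is the following statement.

\begin{proposition}\label{prop:block}
In either setting, for $w$ small enough, there is a union $U\subset\Omega$ of at most $e^{C\ell\log\ell}$ atoms such that $h=1-\one_U$ satisfies $\|\Pi(h-g)\|\le e^{-\ell^2}$.
\end{proposition}

Since $\cP$ contains the constants, Proposition \ref{prop:block} and \eqref{eq:g} show that both $F=h$ and $F=g$ satisfy
\begin{equation}\label{eq:weak}
F\ge0,\qquad \E F\le1,\qquad \|1-F\|_1\le2w,\qquad\|1-F\|^2\le2w .
\end{equation}
In this section, $d$ is a large power of $4$, $N=d(d+2)/2$ and $w=(\log2)/N$. Thus $\ell\sim\log N\sim2\log d$.

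\subsection{Bounding the correlations}
We start with the Boolean setting, in which the blocks can be disjoint.

\begin{proposition}\label{prop:B}
In setting (B) with $n=Nm$, there are a random target $f$ with at most $e^{C\ell\log\ell}$ atoms and a deterministic $\bar f$ such that, for an independent copy $f'$ of $f$,
\begin{equation}\label{eq:goal}
\|\bar f-\tfrac12\|_1=o(1),\qquad \E|\langle f-\bar f,f'-\bar f\rangle|\le e^{-c\ell^2/\log\ell}.
\end{equation}
\end{proposition}
\begin{proof}
Split $x$ into blocks $x^1,\dots,x^N\in\Omega$. Let $f_0=\prod_ih(x^i)$ and $\bar f=\prod_ig(x^i)$. The target is $f=f_0\circ\pi$, where $\pi$ is a uniform permutation of the $n$ coordinates. As $Q$ is affine, $\bar f$ depends only on the sum of all coordinates. Hence $f-\bar f=\Delta\circ\pi$ with $\Delta=f_0-\bar f$.

By \eqref{eq:weak}, the Fourier coefficients of $F\in\{h,g\}$ satisfy
\[
\sum_S|\widehat F(S)|\,m^{-|S|}\le1+4w,\qquad \sum_S\widehat F(S)^2e^{|S|/m}\le1+6w .
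\]
Both sums are multiplicative over blocks, so they are $O(1)$ for $f_0$ and for $\bar f$. It follows that
\[
L_t:=\sum_{|S|=t}|\widehat\Delta(S)|\le Cm^t,\qquad \sum_{|S|>\sqrt n}\widehat\Delta(S)^2\le Ce^{-\sqrt n/m}.
\]
For $|S|\le T$, the coefficients of $f_0$ and $\bar f$ are products of $N$ numbers in $[-1,1]$, and corresponding factors differ by at most $e^{-\ell^2}$. Therefore
\[
\sum_{|S|\le T}\widehat\Delta(S)^2\le(n+1)^TN^2e^{-2\ell^2}\le e^{-\ell^2}.
\]
We apply Cauchy--Schwarz to the low and high levels. On the other levels, we use that $\pi(S)$ is uniform among the sets of size $|S|$. This gives
\[
\E|\langle\Delta,\Delta\circ\pi\rangle|\le e^{-\ell^2}+Ce^{-\sqrt n/m}+\sum_{T<t\le\sqrt n}L_t^2\Big/\binom nt .
\]
In the last sum $\binom nt\ge n^{t/2}$, so this sum is $O(n^{-T/3})$. The second claim follows.

With probability at least $1-2Ne^{-c\ell^4}$, all blocks lie in $\cT$, and then $\bar f=e^{-wN(1+o(1))}=\frac12+o(1)$. Since $\|\bar f\|=O(1)$, the first claim follows.
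\end{proof}

In the Gaussian setting $\log g$ has degree four, and we need many more blocks than an orthogonal decomposition allows. The next lemma shows that weak blocks still interact only through their low-degree moments, as long as they are separated.

\begin{lemma}\label{lem:swap}
Let $v_1,\dots,v_{2N}\in\RR^d$ be unit vectors with $|v_i\cdot v_j|\le d^{-1/4}$ for $i\neq j$. Let $X\in\RR^{d\times m}$ be standard Gaussian, and $Z_i=X^\top v_i$. As the functions $F_i$ range over $\{h,g\}$, the number $\E\prod_iF_i(Z_i)$ varies by at most $e^{-c\ell^2/\log\ell}$.
\end{lemma}
\begin{proof}
Let $M_\theta F(z)=\E F(\theta z+\sqrt{1-\theta^2}\,Z)$, with $Z$ standard Gaussian. This operator multiplies Hermite polynomials of degree $t$ by $\theta^t$. Nelson's inequality \cite{Nelson} states that $\|M_\theta F\|_q\le\|F\|_p$ if $1<p\le q$ and $\theta^2\le(p-1)/(q-1)$. We take $q=\ell^4$, $p=q/(q-1)$ and $L=\lceil\ell^2\rceil$.

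Let $|S|<L$ and $i\notin S$. The Gram matrix of $(v_j)_{j\in S}$ is at least $\frac12I$. The projection of $v_i$ on their span thus has norm $\theta\le\sqrt{2L}\,d^{-1/4}$. The conditional mean of $F(Z_i)$ given $(Z_j)_{j\in S}$ is $M_\theta F$ evaluated at a standard Gaussian vector. Put $y_S=\prod_{j\in S}(1-F_j(Z_j))\in[0,1]$. H\"older's inequality gives
\begin{equation}\label{eq:holder}
|\E[F(Z_i)y_S]|\le\|M_\theta F\|_q\,(\E y_S)^{1/p}.
\end{equation}
Note that $a^{1/p}\le\frac32a$ whenever $a\ge w^L$. For $F=1-F_i$, Nelson's inequality and \eqref{eq:weak} give $\|M_\theta F\|_q\le(2w)^{1/p}$. Induction on $|S|$ in \eqref{eq:holder} then yields $\E y_S\le(3w)^{|S|}$ for all $|S|\le L$.

For $F=h-g$, we use $M_\theta=M_{1/\sqrt q}M_{\theta\sqrt q}$ and $\theta\sqrt q\le d^{-1/5}$ to get
\[
\|M_\theta(h-g)\|_q\le\|M_{\theta\sqrt q}(h-g)\|\le e^{-\ell^2}+d^{-T/5}=:\eta .
\]
By the Bonferroni inequalities, with $S$ ranging over sets that avoid $i$,
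\[
\Big|\prod_{j\ne i}F_j(Z_j)-\sum_{|S|<L}(-1)^{|S|}y_S\Big|\le\sum_{|S|=L}y_S .
\]
Since $|h-g|\le1$, exchanging $h$ and $g$ at the index $i$ changes the expectation by at most
\[
\tfrac32\,\eta\,(1+3w)^{2N}+\frac{(6wN)^L}{L!}\le C\eta .
\]
At most $2N$ exchanges are needed, and $2NC\eta\le e^{-c\ell^2/\log\ell}$.
\end{proof}

\begin{proposition}\label{prop:G}
In setting (G) with $n=dm$, there are a random target $f$ with at most $e^{C\ell\log\ell}$ atoms and a deterministic $\bar f$ satisfying \eqref{eq:goal}.
\end{proposition}
\begin{proof}
Since $d$ is a power of $4$, there are $d/2+1$ orthonormal bases of $\RR^d$ such that vectors from different bases have inner product $\pm d^{-1/2}$ \cite{CS,CCKS}. Let $u_1,\dots,u_N$ be their vectors, and let $u$ be uniform on the sphere. Then
\[
\Big\|\frac1N\sum_iu_i^{\otimes4}-\E u^{\otimes4}\Big\|_{\rm HS}^2=\frac1{N^2}\sum_{i,j}(u_i\cdot u_j)^4-\frac3{d(d+2)}=\frac{3}{2N}-\frac3{d(d+2)}=0 .
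\]
Thus $\sum_iu_i^{\otimes4}$ is invariant under the orthogonal group, and so is $\sum_iu_i^{\otimes2}$. Identify $\RR^n$ with $\RR^{d\times m}$. For a Haar orthogonal matrix $O$, set
\[
f(X)=\prod_ih(X^\top Ou_i),\qquad \bar f(X)=\prod_ig(X^\top Ou_i).
\]
The function $f$ is an intersection of at most $Ne^{C\ell\log\ell}$ halfspaces. The function $\log\bar f$ is a linear combination of $1$, $\sum_i|X^\top Ou_i|^2$ and $\sum_i|X^\top Ou_i|^4$, so it does not depend on $O$. As $0\le\bar f\le1$, the first claim follows as in Proposition \ref{prop:B}.

For independent $O,O'$, the $2N$ vectors $Ou_i$, $O'u_j$ satisfy the hypothesis of Lemma \ref{lem:swap}, except with probability $2N^2e^{-\sqrt d/2}$. Expanding $\langle f-\bar f,f'-\bar f\rangle$ gives four expectations of the form considered there, two with each sign. The inner product is always at most $1$ in absolute value, so the second claim follows.
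\end{proof}

\subsection{Lower bounds}
We can now state our main results. In both, $o(1)$ refers to $k\to\infty$ and is uniform in $n$.

\begin{theorem}\label{thm:G}
There are $c,C>0$ such that the following holds for all large $k$ and all $n\ge k^{C/\log\log k}$. There are a distribution on intersections of at most $k$ halfspaces of $\RR^n$, and a valid oracle for the standard Gaussian measure, against which every SQ algorithm with budget $k^{c\log k/(\log\log k)^3}$ has expected error at least $\frac12-o(1)$.
\end{theorem}

\begin{theorem}\label{thm:B}
The same statement holds for monotone DNF formulas with at most $k$ terms, under the uniform measure on $\{-1,1\}^n$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:G} and \ref{thm:B}]
Take the largest power $d$ of $4$ for which the bound $e^{C\ell\log\ell}$ of Propositions \ref{prop:B} and \ref{prop:G} is at most $k$. Then $\ell\asymp\log k/\log\log k$. The dimension is at most $Nm=k^{O(1/\log\log k)}$, and adding unused coordinates preserves \eqref{eq:goal}. Lemma \ref{lem:sq} applies with
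\[
\delta=e^{-c\ell^2/\log\ell}=\exp\big(-\Theta(\log^2k/(\log\log k)^3)\big),
\]
and we take $W=\delta^{-1/8}$.
\end{proof}

\begin{remark}
At fixed accuracy, both classes can be learned by estimating their Hermite or Fourier coefficients up to degree $O(\log k)$; see \cite{KOS} and \cite[Chapter 4]{OD}. This is an SQ algorithm with budget $n^{O(\log k)}$. Consequently, at any fixed error in $(0,\frac12)$, the optimal budget for $k=n$ is $\exp((\log n)^{2-o(1)})$ in both settings.
\end{remark}

\section{Construction of a block}\label{sec:block}
This section proves Proposition \ref{prop:block}. Adding atoms can only enlarge a union, so the linear step must leave room for the later corrections. We therefore aim slightly off $Q$. We call a univariate polynomial $R$ \emph{small} if its degree is at most $T$ and the absolute values of its coefficients sum to at most $w^{3/8}$.

\subsection{Linear step}
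The next lemma solves the linear problem. The positive measure is encoded by a function $\psi$, whose convexity will make the complement of each Gaussian cluster convex. The proof is in Appendix \ref{app:profile}.

\begin{lemma}\label{lem:profile}
Let $R$ be small. There is $\psi\in C^1(\RR)$ with $|\psi(0)|\le1$ and $10D\le\psi'\le40D$, affine on $(-\infty,-1]$ and on $[1,\infty)$, and convex in setting (G), such that
\begin{equation}\label{eq:profile}
\Psi(s):=e^{\alpha s}\int_\RR e^{-y}\big(1-\exp(-e^{s+\psi(y)})\big)\,dy=Q(s)-R(s)+O(w)\qquad\text{for }|s|\le\tfrac1{10}.
\end{equation}
\end{lemma}

\begin{proposition}\label{prop:linear}
Let $R$ be small. There is a union $V\subset\Omega$ of at most $e^{C\ell\log\ell}$ atoms such that
\[
\big\|\Pi\big(\one_V-wQ(s)+wR(s)\big)\big\|\le\Lambda w^2 .
\]
In particular, $\mu(V)\le2w$.
\end{proposition}
\begin{proof}
We take for $V$ the union of a Poisson process of clusters, each of which is a union of atoms. Let $I(x)$ be the mean number of clusters containing $x$, and $I(x,x')$ the mean number containing both $x$ and $x'$. We will arrange that the mean total number of atoms is at most $e^{C\ell\log\ell}$, and that
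\begin{equation}\label{eq:I}
I(x)=w\Psi(s(x))+O(w^2)\quad(x\in\cT),\qquad I(x,x')\le Cw^4,
\end{equation}
the latter outside a set of pairs of measure $Ce^{-c\ell^4}$. For $x\in\cT$, Lemma \ref{lem:profile} gives
\begin{equation}\label{eq:pi}
\pi_x(y):=1-\exp(-e^{s(x)+\psi(y)})\le C\min(1,e^{2y}).
\end{equation}
Hence the range $|y|>b/2$ contributes only $O(e^{-b/2})$ to the integral in \eqref{eq:profile}.

\emph{Setting (B).} A random term of rate $a$ is the conjunction of a Poisson$(a)$ number of independent uniform coordinates. It contains $x$ with probability $e^{-a/2}e^{ar(x)/2}$. Draw a Poisson process of points $y\in[-b/2,b/2]$ with intensity $we^{b/2}e^{-y}dy$. For each point, draw one random term of rate $b$ and a Poisson$(e^{\psi(y)+\beta/2})$ number of random terms of rate $\beta$. The cluster is the intersection of the first term with the union of the others, which is a union of atoms. As $\psi(b/2)\le1+\beta$, the mean number of atoms is $e^{O(\beta)}$.

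The first term contains $x$ with probability $e^{-b/2}e^{\alpha s(x)}$. The union of the others contains it with probability $\pi_x(y)$. This gives the formula for $I(x)$. Outside a set of pairs of measure $e^{-cm}$, at most $3m/8$ coordinates satisfy $x_i=x_i'=1$. For such pairs with $x\in\cT$, we get $I(x,x')\le Cwe^{b/2-5b/8}=Cw^4$.

\emph{Setting (G).} Interpolate $\psi$ linearly on a grid of $[-1,1]$ with mesh at most $w/(40D)$. This gives a convex function $\tilde\psi$ with $|\tilde\psi-\psi|\le w$, which is a maximum of $O(D/w)$ affine functions. Draw a Poisson process of parents $(v_0,t_0)$ and, for each parent, an independent Poisson process of children $(v,t)$. Their respective intensities are
\[
we^{-b/2}\,\cN(0,\tfrac bmI)(dv_0)\,e^{t_0}\one_{t_0\le3b}\,dt_0,\qquad e^{-\beta/2}\,\cN(0,\tfrac\beta mI)(dv)\,e^{t}\one_{t\le3\beta}\,dt .
\]
The cluster of a parent is the union, over its children, of the sets
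\[
\{x:\ v\cdot x+\tilde\psi(v_0\cdot x-t_0)>t\}.
\]
Each of these is a union of $O(D/w)$ halfspaces. The mean number of atoms is again $e^{O(\beta)}$.

Fix $x\in\cT$ and put $\rho=1+r(x)$. By exponential tilting, the values $y=v_0\cdot x-t_0$ have intensity
\[
we^{\alpha s(x)}e^{-y}\,\PP\big(\cN(b\rho,b\rho)\le3b+y\big)\,dy .
\]
This probability is $1-O(w)$ for $y\ge-b/2$. Given the parent, the number of children whose set contains $x$ is Poisson. Its mean is nondecreasing in $y$, and lies between
\[
e^{s(x)+\tilde\psi(y)}\,\PP\big(\cN(\beta\rho,\beta\rho)\le3\beta-\tilde\psi(y)\big)\quad\text{and}\quad e^{s(x)+\tilde\psi(y)} .
\]
This second probability is $1-O(w)$ when $\tilde\psi(y)\le\beta/2$. For larger $y$, the mean is at least $e^{\beta/2}/2$. In all cases the cluster contains $x$ with probability $(1+O(w))\pi_x(y)$, and the formula for $I(x)$ follows.

Now let $x'\in\cT$ and $y'=v_0\cdot x'-t_0$. The probability that the cluster contains both points is at most the geometric mean of the two individual probabilities. By \eqref{eq:pi}, this is at most $Ce^{(y+y')/2}e^{-|y|/2}$. Integrating over $t_0$ and then over $v_0$ gives
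\[
I(x,x')\le Cwe^{-b/2}\,\E e^{v_0\cdot(x+x')/2}=Cw\exp\Big(-\frac b2+\frac{b|x+x'|^2}{8m}\Big).
\]
This is at most $Cw^4$ when $|x+x'|^2\le3m$, which fails with probability at most $e^{-cm}$.

\emph{The linearization error.} In both settings $\E\one_V(x)=1-e^{-I(x)}$, which on $\cT$ differs from its linearization $I(x)$ by $O(w^2)$. By \eqref{eq:profile} and \eqref{eq:I},
\[
\|\E\one_V-wQ(s)+wR(s)\|=O(w^2).
\]
Here $\cT^c$ is negligible, because $Q(s)$ and $R(s)$ are bounded in $L^4$. Moreover,
\[
\mathrm{Cov}(\one_V(x),\one_V(x'))=e^{-I(x)-I(x')}\big(e^{I(x,x')}-1\big)\in[0,I(x,x')].
\]
This kernel is bounded by $1$, so by \eqref{eq:I} its norm in $L^2(\mu\otimes\mu)$ is $O(w^4)$. Summing over an orthonormal basis of $\cP$ gives $\E\|\Pi(\one_V-\E\one_V)\|^2\le C\Lambda w^4$. By Markov's inequality, some realization of $V$ satisfies both the norm bound and the bound on the number of atoms. Testing against the constant function gives $\mu(V)\le2w$.
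\end{proof}

\subsection{Nonlinear step}
Let $j_0=\lceil\frac32\log_2(1/w)\rceil$ and $j_1=\lceil2\ell^2\rceil$. The next lemma, proved in Appendix \ref{app:atoms}, says that the atoms of each scale can move the moments in every direction.

\begin{lemma}\label{lem:atoms}
For each integer $j\in[j_0,j_1]$ there is a random atom $B_j$, whose law is invariant under orthogonal maps in (G) and under permutations in (B), such that:
\begin{itemize}
\item[(i)] $\PP(x\in B_j)\le C2^{-j}$ for every $x\in\cT$;
\item[(ii)] $\|\Pi\one_{B_j}\|\le\Lambda2^{-j}$ almost surely;
\item[(iii)] $\E\langle\one_{B_j},p\rangle^2\ge2\Lambda^{-1}4^{-j}\|p\|^2$ for every $p\in\cP$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:block}]
Let $M=\lceil\Lambda^8\rceil$. Take independent copies $B_{j,i}$ of $B_j$, for $j_0\le j\le j_1$ and $1\le i\le M$. Put
\[
z_{j,i}=\Pi\one_{B_{j,i}},\qquad \varepsilon_j=\frac{M2^{-j}}{2\Lambda^2}.
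\]

\emph{Initialization.} The mean of $\frac12\sum_{j,i}z_{j,i}$ is an invariant element of $\cP$. It therefore equals $wR(s)$ for a polynomial $R$ of degree at most $T$. By (ii), $\|R(s)\|\le C\Lambda^9w^{1/2}$. On $\cT$, the function $r$ takes $T+1$ values spaced by $2/m$. Lagrange interpolation and \eqref{eq:proj} bound the sum of the absolute values of the coefficients, in the variable $r$, by
\[
(T+1)m^T\Lambda\|R(s)\|\le C\Lambda^{11}w^{1/2}\le w^{3/8}.
\]
Passing to $s=\beta r/2$ only decreases the coefficients, so $R$ is small. We fix the deterministic set $V$ that Proposition \ref{prop:linear} gives for this $R$.

Let $O_{j,i}$ be the union of $V$ and of all $B_{j',i'}$ with $(j',i')\ne(j,i)$. We claim that, with probability $1-o(1)$, the following hold for every $j$:
\begin{gather}
\Big\|\frac12\sum_{j',i}z_{j',i}-wR(s)\Big\|\le\frac{\varepsilon_{j_0}}2,\label{eq:e1}\\
\Sigma_j:=\sum_iz_{j,i}\otimes z_{j,i}\succeq M\Lambda^{-1}4^{-j}\,\mathrm{Id}_{\cP},\label{eq:e2}\\
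\sum_i\mu(B_{j,i}\cap O_{j,i}\cap\cT)\le\sqrt w\,M2^{-j}.\label{eq:e3}
\end{gather}
The left side of \eqref{eq:e1} has mean square at most $M\Lambda^24^{-j_0}\le4\varepsilon_{j_0}^2/\Lambda^2$. Next, $\E\|\Sigma_j-\E\Sigma_j\|^2_{\rm HS}\le M\Lambda^416^{-j}$. By (iii), \eqref{eq:e2} thus fails with probability at most $\Lambda^6/M\le\Lambda^{-2}$. Finally, by (i) and independence, the left side of \eqref{eq:e3} has mean at most
\[
CM2^{-j}\big(\mu(V)+CM2^{-j_0}\big)\le CwM2^{-j}.
\]
Markov's inequality and a union bound over the $O(\ell^2)$ scales prove the claim. We fix such a realization.

\emph{Iteration.} Starting from $U_{j_0}=V$, we obtain $U_{j+1}$ by adding some of the atoms $B_{j,i}$ to $U_j$. The residual counts the scales not yet processed with weight one half:
\[
e_j=\Pi(1-g)-\Pi\one_{U_j}-\frac12\sum_{j'\ge j}\sum_iz_{j',i}.
\]
We maintain $\|e_j\|\le\varepsilon_j$. For $j=j_0$ this follows from \eqref{eq:g}, Proposition \ref{prop:linear} and \eqref{eq:e1}, because $\Lambda w^2=o(\varepsilon_{j_0})$.

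Assume $\|e_j\|\le\varepsilon_j$, and let $\xi_i=\langle z_{j,i},\Sigma_j^{-1}e_j\rangle$. Then $\sum_i\xi_iz_{j,i}=e_j$, and $|\xi_i|\le\frac12$ by (ii) and \eqref{eq:e2}. Consider independent Bernoulli variables with means $\frac12+\xi_i$. Computing a variance shows that there are $\sigma_i\in\{0,1\}$ with
\[
\Big\|e_j-\sum_i(\sigma_i-\tfrac12)z_{j,i}\Big\|\le\tfrac12\sqrt M\,\Lambda2^{-j}\le\tfrac12\varepsilon_{j+1}.
\]
Let $U_{j+1}=U_j\cup\bigcup_{\sigma_i=1}B_{j,i}$. The linearization error of this update is the function $F_j$ defined by
\[
\one_{U_{j+1}}=\one_{U_j}+\sum_i\sigma_i\one_{B_{j,i}}-F_j,\qquad 0\le F_j\le\sum_i\one_{B_{j,i}\cap O_{j,i}} .
\]
By \eqref{eq:proj} and \eqref{eq:e3}, we have $\|\Pi F_j\|\le\Lambda\sqrt w\,M2^{-j}+Me^{-\ell^3}\le\frac12\varepsilon_{j+1}$. Since
\[
e_{j+1}=e_j-\sum_i(\sigma_i-\tfrac12)z_{j,i}+\Pi F_j,
\]
we get $\|e_{j+1}\|\le\varepsilon_{j+1}$.

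The final set $U=U_{j_1+1}$ has at most $Mj_1=e^{O(\ell)}$ more atoms than $V$. It satisfies $\|\Pi(h-g)\|=\|e_{j_1+1}\|\le M2^{-2\ell^2}\le e^{-\ell^2}$.
\end{proof}

\section{Conclusion}
Convexity and monotonicity force some low-degree moments to be nonzero, but we have shown that these moments need not carry any information about the target. As a result, Gaussian polytopes and monotone DNF formulas have quasi-polynomial SQ complexity even without noise, with an exponent determined up to a power of $\log\log k$.

Two questions remain open. The first is whether the factor $(\log\log k)^3$ can be removed. The second is whether a similar bound holds for all algorithms under a standard hardness assumption. Our argument does not give a reduction of this kind.

\appendix
\section{Proof of Lemmas \ref{lem:profile} and \ref{lem:atoms}}\label{app}
We first solve the one-dimensional moment problem of Lemma \ref{lem:profile}. We then prove Lemma \ref{lem:atoms} in each setting.

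\subsection{The profile}\label{app:profile}
We use two classical facts about a polynomial $p$ of degree at most $J$ with $|p|\le1$ on $[0,1]$. Markov's polynomial inequality gives $|p'|\le2J^2$ on $[0,1]$. Chebyshev's growth bound gives $|p(\lambda)|\le(4\lambda)^J$ for $\lambda\ge1$.

\paragraph{A signed solution.} By Taylor's formula, $\cA=\Gamma(1+\alpha-\partial_s)$ on polynomials. Since $1/\Gamma$ is entire, its Taylor coefficients at $1+\alpha$ are uniformly bounded. In degree at most $T$, the operator $\cA^{-1}$ therefore increases the $\ell^1$ norm of the coefficients by a factor at most $C(T+1)T^T\le\Lambda$.

Let $P=P_0-\cA^{-1}R$. The coefficients of $P-P_0$ have $\ell^1$ norm at most $w^{1/3}$. Using $|u|^T\le(2T)^Te^{|u|/2}$ for the second bound, we get
\[
\|P-P_0\|_{C^2[-D,D]}\le w^{1/4},\qquad |P(u)|\le Ce^{|u|/2}\quad(u\in\RR).
\]
Write $Z=e^s$ and $G_0(\lambda)=\lambda^\alpha P(-\log\lambda)$. Substituting $t=\lambda Z$ in \eqref{eq:A} gives
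\begin{equation}\label{eq:signed}
Q(s)-R(s)=Z^{1+\alpha}\int_0^\infty e^{-\lambda Z}G_0(\lambda)\,d\lambda .
\end{equation}

\paragraph{Modifying the tails.} On $[-D,D]$ we have $|2\alpha u|\le\frac1{10}$. Direct computation gives, on this interval,
\begin{equation}\label{eq:margin}
1.7\alpha\le(\log P_0)'\le2.3\alpha,\qquad\text{and}\qquad(\log P_0)''\ge2\alpha^2\ \text{ in (G)}.
\end{equation}
Let $H_1=P$ on $[-D,D]$, extended so that $\log H_1$ is $C^1$ and is affine on each remaining half-line. Then $H_1(u)\le Ce^{|u|/2}$. Put $G_1(\lambda)=\lambda^\alpha H_1(-\log\lambda)$ and $\epsilon=e^{-D}=J^{-26}$. The functions $G_0$ and $G_1$ agree on $[\epsilon,1/\epsilon]$.

For $p$ of degree at most $J$, write $\|p\|_\infty=\max_{[0,1]}|p|$ and
\[
\mathcal L(p)=\int_0^\infty p(\lambda)e^{-\lambda}(G_0-G_1)(\lambda)\,d\lambda .
\]
The preceding bounds give
\[
|\mathcal L(p)|\le C\|p\|_\infty\Big(\int_0^\epsilon\lambda^{-1/2}d\lambda+\int_{1/\epsilon}^\infty(4\lambda)^{J+1}e^{-\lambda}d\lambda\Big)\le C\sqrt\epsilon\,\|p\|_\infty .
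\]

\paragraph{Restoring the moments.} Let $\omega(\lambda)=(\lambda-\epsilon)^3(1-\lambda)^3\one_{[\epsilon,1]}(\lambda)$, which is $C^2$. By Markov's polynomial inequality, $|p|\ge\frac12\|p\|_\infty$ on a subinterval of $[0,1]$ of length $1/(4J^2)$. On the middle half of this subinterval, $\omega\ge cJ^{-6}$. Hence
\[
\int p^2\omega\ge cJ^{-8}\|p\|_\infty^2 .
\]
Let $q$ be the polynomial of degree at most $J$ with $\int pq\,\omega=\mathcal L(p)$ for all such $p$. Taking $p=q$ gives $\|q\|_\infty\le CJ^8\sqrt\epsilon$. Therefore $\|q\|_{C^2[0,1]}\le CJ^{12}\sqrt\epsilon=C/J$. Define
\[
G=G_1+e^\lambda q\,\omega,\qquad H(u)=e^{\alpha u}G(e^{-u}).
\]
The function $Z\mapsto\int_0^\infty e^{-\lambda Z}(G-G_0)\,d\lambda$ is holomorphic and bounded by $C$ on the disk $|Z-1|\le\frac12$. By the choice of $q$, it vanishes at $Z=1$ together with its first $J$ derivatives. Schwarz's lemma bounds it by $C(2|Z-1|)^{J+1}$. For $|s|\le\frac1{10}$ this is at most $Ce^{-J}\le Cw$. With \eqref{eq:signed}, we obtain
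\begin{equation}\label{eq:positive}
Z^{1+\alpha}\int_0^\infty e^{-\lambda Z}G(\lambda)\,d\lambda=Q(s)-R(s)+O(w).
\end{equation}

\paragraph{Definition of $\psi$.} The function $H-H_1$ is supported in $[0,D]$, and its $C^2$ norm is $O(1/J)=o(\alpha^2)$. By \eqref{eq:margin}, $H$ is positive and $1.6\alpha\le(\log H)'\le2.4\alpha$ on $\RR$. In (G), $\log H$ is also convex. Consider
\[
Y(v)=-\log G(e^v)=-\alpha v-\log H(-v).
\]
This function is $C^1$, affine on each side of $[-D,D]$, and concave in (G). It satisfies $0.6\alpha\le Y'\le1.4\alpha$ and $Y(0)=O(w^{1/4})$. Its inverse $\psi=Y^{-1}$ therefore has the regularity, bounds and convexity required in Lemma \ref{lem:profile}.

Finally, $G(\lambda)=\int e^{-y}\one_{\{e^{\psi(y)}>\lambda\}}\,dy$. By Fubini's theorem, the left side of \eqref{eq:positive} equals $\Psi(s)$. This proves Lemma \ref{lem:profile}. \qed

\subsection{Random atoms}\label{app:atoms}
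In both settings our atom has measure at most $2^{-j}$, so (ii) follows from \eqref{eq:proj}. For (iii), it is enough to prove $\E\langle\one_{B_j},p\rangle^2\ge m^{-O(T)}4^{-j}$ when $\|p\|=1$, with an absolute implied constant.

\paragraph{Setting (B).} Choose a size uniformly in $\{j,\dots,j+T\}$, and then a uniform set $A$ of that size. Let $B_j$ be the corresponding term. For $x\in\cT$,
\[
\PP(x\in B_j)\le\Big(\frac{1+r(x)}2\Big)^j\le C2^{-j},
\]
which is (i). We have $\langle\one_{B_j},p\rangle=2^{-|A|}K(A)$, where $K(A)=\sum_{S\subset A}\widehat p(S)$.

Choose $S$ maximizing $(4m)^{|S|}|\widehat p(S)|$. Then $|S|\le T$ and $|\widehat p(S)|\ge m^{-O(T)}$. For every set $A'$ of size $j$ disjoint from $S$,
\[
\sum_{S'\subset S}(-1)^{|S\setminus S'|}K(A'\cup S')=\sum_{S''\subset A'}\widehat p(S\cup S'').
\]
By maximality, the terms with $S''\neq\emptyset$ have total modulus at most $(e^{1/4}-1)|\widehat p(S)|\le\frac12|\widehat p(S)|$. Hence some $S'\subset S$ satisfies $|K(A'\cup S')|\ge2^{-T-1}|\widehat p(S)|$.

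Different sets $A'$ give different sets $A'\cup S'$. There are at least $\frac12\binom mj$ choices of $A'$, because $jT=o(m)$. Each resulting set is drawn with probability at least $\big((T+1)m^T\binom mj\big)^{-1}$. This proves (iii).

\paragraph{Setting (G).} Let $\gamma$ be the standard normal density, and define $t_j$ by $\int_{t_j}^\infty\gamma=2^{-j}$. Then $1\le t_j\le2\ell$. Let $B_j=\{v\cdot x>t\}$, where $v$ is uniform on the sphere and $t$ is independent and uniform in $I_j=[t_j,t_j+1/t_j]$.

The function $x\mapsto\PP(x\in B_j)$ is radial and nondecreasing in $|x|$. A centered Gaussian vector with covariance $\sigma^2I$, where $\sigma^2=1+2\ell^{-2}$, has squared norm above $m(1+\ell^{-2})$ with probability at least $\frac12$. Therefore, for $x\in\cT$,
\[
\PP(x\in B_j)\le2\int_{t_j/\sigma}^\infty\gamma\le C2^{-j},
\]
where we used $t_j(t_j-t_j/\sigma)\le4$. This is (i).

Let $A_0,\dots,A_T$ be the symmetric tensors of Hermite coefficients of $p$, normalized so that $\sum_i\|A_i\|_{\rm HS}^2=1$. The polynomial $p_v(u)=\E[p(x)\mid v\cdot x=u]$ has coefficients $\langle A_i,v^{\otimes i}\rangle$ in the orthonormal Hermite basis. For a standard Gaussian vector $Z$, the Hermite component of degree $i$ of $\langle A_i,Z^{\otimes i}\rangle$ has squared norm $i!\,\|A_i\|_{\rm HS}^2$. Hence
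\[
\E_v\|p_v\|^2=\sum_i\frac{\E\langle A_i,Z^{\otimes i}\rangle^2}{\E|Z|^{2i}}\ge(2m)^{-T}.
\]

Now fix $v$. Lagrange interpolation at $T+1$ equally spaced points of $I_j$ gives $\max_{I_j}|p_v|\ge m^{-O(T)}\|p_v\|$. The Hermite expansion gives $\max_{I_j}|p_v'|\le m^{O(T)}\|p_v\|$. Also, $\gamma\ge c2^{-j}$ on $I_j$. The function
\[
t\longmapsto\langle\one_{\{v\cdot x>t\}},p\rangle=\int_t^\infty p_v\,\gamma
\]
thus has a derivative of constant sign, and of modulus at least $m^{-O(T)}2^{-j}\|p_v\|$, on a subinterval of $I_j$ of length $m^{-O(T)}$. Its mean square on $I_j$ is consequently at least $m^{-O(T)}4^{-j}\|p_v\|^2$. Averaging over $v$ proves (iii), and completes the proof of Lemma \ref{lem:atoms}. \qed

\end{document}
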